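# The singular times of the Stefan problem have dimension zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in every space dimension, the set of times at which the free boundary of the one-phase Stefan problem has a singular point has Hausdorff dimension zero. The previous bounds were dimension at most $1/2$ in $\mathbb R^3$ and Lebesgue measure zero in $\mathbb R^4$. In dimensions $n\ge5$, even smoothness for almost every time is new.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be open, $n\ge2$, and let $u\in L^\infty(\Omega\times(0,T))$ solve the Stefan problem in the form

$$\Delta u-\partial_tu=\chi_{\{u>0\}},\qquad u\ge0,\qquad \partial_tu\ge0,\qquad \partial_tu>0\ \text{ in }\{u>0\}.\tag{1.1}$$

By Caffarelli [Ca] and Kinderlehrer–Nirenberg [KN], the free boundary $\partial\{u>0\}$ is smooth outside a relatively closed singular set $\Sigma$. At $z\in\Sigma$ the blow-up of $u$ is a polynomial $p_z(x)=\frac12x\cdot M_zx$, with $M_z\ge0$ and $\operatorname{tr}M_z=1$. The *top stratum* $\Sigma_{n-1}$ is the set where $M_z$ has rank one. The set of *singular times* is
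$$\mathcal S=\pi_t(\Sigma),\qquad \pi_t(x,t)=t.$$

**Previous results.** Figalli, Ros-Oton and Serra [FRS, Theorem 1.3] found a subset $\Sigma^\infty\subset\Sigma$ such that $\dim_{\mathcal H}\pi_t(\Sigma^\infty)=0$ and $\Sigma\setminus\Sigma^\infty$ has parabolic dimension at most $n-2$. They deduced that $\dim_{\mathcal H}\mathcal S=0$ if $n=2$, and that $\dim_{\mathcal H}\mathcal S\le\frac12$ if $n=3$. They suggested that $\frac12$ might be optimal.

Colombo [Co] proved that $\mathcal S$ has measure zero if $n=4$. He also obtained an expansion of order $3+\beta$ at every point of $\Sigma_{n-1}$, and pointed out that his methods do not apply to the lower strata, which matter for $n=5$. To my knowledge, no bound on the size of $\mathcal S$ was available for $n\ge5$.

**Theorem 1.** *Let $n\ge2$ and let $u$ be a bounded solution of (1.1). If $E$ is a compact subset of $\Sigma_{n-1}$ or of $\Sigma\setminus\Sigma_{n-1}$, then $\pi_t(E)$ has upper Minkowski dimension zero. Consequently*
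$$\dim_{\mathcal H}\mathcal S=0,$$
*and $\mathcal S$ also has packing dimension zero. In particular, for all $t$ outside a set of dimension zero, the free boundary at time $t$ is a $C^\infty$ hypersurface.*

Thus the conclusion on times in [FRS, Theorem 1.3] holds for the whole singular set, and the bound $\frac12$ is not sharp. We do not address whether $\mathcal S$ is countable.

**Idea of the proof.** Fix $z_0\in E$ and consider the translates $u(z+\cdot)$ with $z\in E$ and $|z-z_0|\le\lambda^{50}$. We show that they stay polynomially close to one another down to the scale $r_0=\lambda^N$, where $N$ is arbitrary. We also show that their free boundaries are quantitatively regular in a wide backward paraboloid.

Iterating the maximum principle then shows that the value of $u(z+\cdot)$ at a point of scale $r_0$ is, up to a tiny error, a polynomial in $z$. Its degree does not depend on $\lambda$, and no bound on its coefficients is needed. A semialgebraic Sard lemma confines the corresponding times to boundedly many intervals of length $r_0^{1/2}$.

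Proving Sard-type theorems by polynomial approximation is Yomdin's idea [Yo]. Section 4 uses a three-scale inequality in the spirit of Simon [Si]. Lemmas 7 and 12 adapt barrier arguments from [FRS, Lemmas 5.8 and 13.2], and the use of a region wider than the parabolic one also comes from [FRS].

## 2. Notation and known results

We write $H=\Delta-\partial_t$. The spatial gradient is $\nabla$, the space-time gradient is $D$, and $|z|$ is the Euclidean norm on $\mathbb R^{n+1}$. Set
$$Q_r=B_r\times(-r^2,0],\qquad \widetilde Q_r=B_r\times(-r^2,r^2),\qquad \|w\|_r=\sup_{Q_r}|w|,$$
$$u_z=u(z+\cdot),\qquad u_{z,r}(x,t)=r^{-2}u_z(rx,r^2t).$$
A *solution* is a function $U\ge0$ with $\partial_tU\ge0$ and $HU=\chi_{\{U>0\}}$. If $w$ is the difference of two solutions, then $wHw\ge0$, so $|w|$ is subcaloric.

We always work in a fixed compact neighbourhood of a compact set $E\subset\Sigma$. Constants may depend on $u$, $E$ and the fixed parameters $N,K,\varepsilon$. They never depend on $\lambda$, on the scale, or on the base point in $E$.

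We use five known results.

**(K1) Regularity** [Ca, CF]. We have $u\in C^1$, and $\nabla^2u$ is locally bounded.

In particular $Du=0$ on $\{u=0\}$. If $u(z)=0$, then $u_z(0,t)=0$ for $t\le0$, so
$$u_z(x,t)\le C|x|^2,\qquad|\nabla u_z(x,t)|\le C|x|\qquad(t\le0).\tag{2.1}$$
Since $u$ is Lipschitz and $u+t$ is caloric in $\{u>0\}$, interior estimates give, for $0<m\le1$,
$$u(z)\ge m\quad\Longrightarrow\quad|D^ju(z')|\le C_jm^{-2j}\ \text{ for }|z'-z|\le cm.\tag{2.2}$$
We also recall nondegeneracy: if $u(x,t)>0$, then $\sup_{B_r(x)}u(\cdot,t)\ge r^2/(2n)$.

**(K2) Uniform blow-ups** ([Bl, LM]; see also [FRS, Lemmas 5.6(a) and 7.4(a)]). By the Monneau monotonicity formula, $z\mapsto p_z$ is continuous on $\Sigma$, and
$$\|u_z-p_z\|_r\le\omega(r)r^2\qquad(z\in E),$$
where $\omega$ is nondecreasing and $\omega(0^+)=0$.

**(K3) Flat solutions are smooth** ([Ca, KN], [CPS, §§13–15]; see [BG, Ku] for the higher-order estimates). Given a unit vector $\nu$, call a solution $U$ in $\widetilde Q_2$ *$\nu$-flat* if
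$$|U-\tfrac12(x\cdot\nu)_+^2|\le\varepsilon_0\quad\text{in }\widetilde Q_2.$$
If $\varepsilon_0=\varepsilon_0(n)$ is small, then in $\widetilde Q_{3/2}$ the set $\{U>0\}$ is the region above a smooth graph in the direction $\nu$. All derivatives of this graph, and of $U$ in $\{U>0\}\cap\widetilde Q_{3/2}$, are bounded in terms of $n$ and their order.

After decreasing $\varepsilon_0$, nondegeneracy and interpolation show that $f(s)=U(s\nu,0)$ satisfies, for some $s_0\in[-\frac12,\frac12]$,
$$f=0\text{ on }[-1,s_0],\qquad f'(s_0)=0,\qquad \tfrac12\le f''\le2\ \text{ and }\ |f^{(j)}|\le C_j\ \text{ on }(s_0,1].\tag{2.3}$$

**(K4) Entire elliptic solutions** (Weiss' monotonicity formula and the classification of homogeneous solutions; see [PSU, Chapter 3]). Let $U\ge0$ solve $\Delta U=\chi_{\{U>0\}}$ in $\mathbb R^n$ with at most quadratic growth, and let $0\in\partial\{U>0\}$. Then either $U$ is a homogeneous quadratic polynomial, or it has a blow-up $\frac12(x\cdot\nu)_+^2$ at $0$.

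**(K5) The top stratum** ([Co, Section 4], together with [FRS, Lemmas 8.4 and 9.1]). Let $E\subset\Sigma_{n-1}$ be compact, and write $p_z=\frac12(x\cdot e_z)^2$. There are $\beta\in(0,\frac12)$ and $c,C>0$ such that
$$\|u_z-p_z-q_z\|_r\le Cr^{3+\beta}\qquad(z\in E,\ r\le c).$$
Here $q_z$ is caloric off $\{x\cdot e_z=0\}$. In coordinates $(x',x_n)$ with $x_n=x\cdot e_z$, it has the form
$$q_z=|x_n|\,q_1(x',t)+x_n\,q_2(x',t)+\alpha_1|x_n|^3+\alpha_2x_n^3,$$
where $q_1,q_2$ are parabolically $2$-homogeneous polynomials. All coefficients are bounded by $C$, and
$$q_1(x',0)\le0,\qquad\partial_tq_1\ge c.$$
The last inequality follows by inserting the expansion into the bound $|Q_r|^{-1}\int_{Q_r}\partial_tu_z\ge cr$, which is also recorded in [Co, Section 4]. We use (K5) only in Section 5.

## 3. A criterion for dimension zero

Let $E\subset\Sigma$ be compact. Given an integer $N\ge50$, a small $\lambda>0$ and $z_0\in E$, put
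$$r_0=\lambda^N,\qquad r_1=\lambda^7,\qquad R=\log(1/\lambda),$$
$$E_0=\{z\in E:|z-z_0|\le\lambda^{50}\},\qquad A=\{z\in\mathbb R^{n+1}:\operatorname{dist}(z,E_0)\le r_0^4\}.$$

**Definition 2.** The set $E$ is *tame* if for every $N\ge50$ there is $\lambda_N>0$ such that the following hold for all $\lambda<\lambda_N$ and all $z_0\in E$.

* **(T1)** $\|u_z-u_{z_0}\|_{2Rr}\le\lambda^6r^2$ for all $z\in A$ and $r\in[r_0,r_1]$.

* **(T2)** Let $y=(x,-r^2)$ with $r\in[r_0,r_1]$, $|x|\le Rr$ and $u_{z_0}(y)=2\lambda^6r^2$. Then there is a unit vector $\nu$ with the following property. For each $z\in A$ there is a $\nu$-flat solution $U_z$ such that $U_z(0)>0$ and $U_z=u_{z+y,\lambda r}$ on $\{U_z>0\}$.

* **(T3)** There are a unit vector $e$ with $p_{z_0}(e)\ge c(E)>0$, and numbers $a,b$ with $r_0^3\le a\le r_0^{1/2}b$, such that
$$F(z)=u_z(r_0e,-r_0^2)+u_z(-r_0e,-r_0^2)$$
satisfies $|F|+|\nabla F|\le a$ and $\partial_tF\ge b$ on $E_0$.

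**Proposition 3.** *If $E$ is tame, then $\pi_t(E)$ has upper Minkowski dimension zero.*

For a bounded function $g$ of $z\in A$, define the seminorm
$$[g(z)]_d=\min_{\deg P\le d}\ \sup_{z\in A}|g(z)-P(z)|,$$
where $P$ ranges over polynomials on $\mathbb R^{n+1}$.

The first lemma uses the free boundary condition $u=|\nabla u|=0$ to gain a factor $\lambda$ in this seminorm, at the cost of raising the degree.

**Lemma 4.** *Let $K\ge3$ be an integer. Suppose that each $f_z$, $z\in A$, satisfies (2.3) with $s_0=s_z<0$, and that*
$$f_z(0)\le3\lambda^4,\qquad|f_z-f_{z_0}|\le\lambda^4\ \text{ on }[0,1].$$
*If $\lambda$ is small in terms of $n$ and $K$, then for every $d$,*
$$[f_z(0)]_{Kd}\le C\lambda\max_{0\le i\le K}[f_z(i\lambda)]_d+C\lambda^{K+1},\qquad C=C(n,K).$$

*Proof.* Denote the maximum on the right by $m$. Since $f_z(0)\ge s_z^2/4$, we have $|s_z|\le4\lambda^2$ and $|f_z'(0)|\le8\lambda^2$.

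Let $g_z(s)=\lambda^{-2}f_z(\lambda s)$, and let $\sum_{i=0}^Ka_i(z)s^i$ be its Taylor polynomial at $0$. The two differ by $O(\lambda^{K-1})$ in $C^1([s_z/\lambda,K])$. Inverting a Vandermonde matrix, each $a_i(z)$ is a fixed linear combination of $g_z(0),\dots,g_z(K)$, up to $O(\lambda^{K-1})$. Hence
$$[a_i(z)]_d\le C\lambda^{-2}m+C\lambda^{K-1},\qquad |a_i(z)-a_i(z_0)|\le C\lambda^2.\tag{3.1}$$
Write $\mathbf a=(a_1,\dots,a_K)$ and $\mathbf a^*=(0,a_2(z_0),0,\dots,0)$. We have $a_1=O(\lambda)$, $a_2\in[\frac14,1]$ and $a_i=O(\lambda^{i-2})$ for $i\ge3$. Therefore $|\mathbf a(z)-\mathbf a^*|\le C\lambda$.

For $\mathbf a$ in a ball of fixed small radius about $\mathbf a^*$, the polynomial $q_{\mathbf a}(s)=\sum_{i=1}^Ka_is^i$ has $q_{\mathbf a}''\ge\frac14$ on $[-1,1]$. It has a unique critical point $s(\mathbf a)$ there. By the implicit function theorem,
$$\Psi(\mathbf a)=-q_{\mathbf a}(s(\mathbf a))$$
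is smooth, with uniformly bounded derivatives. Moreover $\partial_{a_i}\Psi=-s(\mathbf a)^i$, which vanishes at $\mathbf a^*$.

Both $g_z$ and $g_z'$ vanish at $s_z/\lambda$. Thus
$$|a_0(z)+q_{\mathbf a(z)}(s_z/\lambda)|+|q'_{\mathbf a(z)}(s_z/\lambda)|\le C\lambda^{K-1}.$$
It follows that $|s(\mathbf a(z))-s_z/\lambda|\le C\lambda^{K-1}$, and so $a_0(z)=\Psi(\mathbf a(z))+O(\lambda^{K-1})$. The same holds with $\Psi$ replaced by its Taylor polynomial $\Psi_K$ of degree $K$ at $\mathbf a^*$.

Let $P_i$ be a best approximation of $a_i$ on $A$ of degree at most $d$, and let $\mathbf P=(P_1,\dots,P_K)$. The second bound in (3.1) gives $|P_i-a_i|\le C\lambda^2$, so $|\mathbf P-\mathbf a^*|\le C\lambda$ on $A$. On the ball of radius $C\lambda$ about $\mathbf a^*$, the gradient of $\Psi_K$ is $O(\lambda)$. Hence
$$|a_0-\Psi_K(\mathbf P)|\le C\lambda\max_i[a_i(z)]_d+C\lambda^{K-1}\qquad\text{on }A.$$
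Since $\Psi_K(\mathbf P)$ has degree at most $Kd$ and $f_z(0)=\lambda^2a_0(z)$, the lemma follows from (3.1). ∎

**Lemma 5 (polynomial approximation).** *Let $E$ be tame, and fix $N\ge50$ and $K\ge3$. Set $d_j=K^{j+1}$ and*
$$G=\{u_{z_0}\ge2\lambda^6|t|\},\qquad \mathcal D_j=\{(x,t):r_0^2\le-t\le r_1^2,\ |x|\le4^{-j}R\sqrt{-t}\}.$$
*For small $\lambda$ and $j=0,\dots,K$,*
$$[u_z(y)]_{d_j}\le C\lambda^j\qquad\text{for all }y\in G\cap\mathcal D_j.$$

*Proof.* For $j=0$ this holds because $u$ is bounded. Assume it for some $j<K$.

Let $\sigma$ be a signed measure on $A$, of total variation at most $1$, that annihilates all polynomials of degree at most $d_{j+1}$. Put
$$V(y)=\int_Au_z(y)\,d\sigma(z).$$
By the Hahn–Banach theorem, $[u_z(y)]_{d_{j+1}}$ is the supremum of $|V(y)|$ over all such $\sigma$. So it suffices to bound $V$.

By (T1), every $u_z$ with $z\in A$ is at least $\lambda^6|t|$ on $G\cap\mathcal D_0$. Hence $HV=\sigma(A)=0$ near this set.

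Let $R'=\frac12 4^{-j}R$ and $\mathcal D'=\mathcal D_0\cap\{|x|\le R'\sqrt{-t}\}$. Every point $y=(x,t)$ of the parabolic boundary of $G\cap\mathcal D'$ is of one of three types.

*(i) $t=-r_1^2$.* Here $u(z_0+y)\ge2\lambda^{20}$, while $|z-z_0|\le2\lambda^{50}$ on $A$. Taylor's formula in $z$ and (2.2) give
$$|V(y)|\le[u_z(y)]_K\le C(\lambda^{50}\lambda^{-40})^{K+1}\le C\lambda^{j+1}.$$

*(ii) $u_{z_0}(y)=2\lambda^6r^2$, where $t=-r^2$.* Take $\nu$ and $U_z$ from (T2), and put $f_z(s)=U_z(s\nu,0)$. Since $f_z(0)>0$, (2.3) holds with $s_0<0$. Thus $f_z$ is positive and increasing on $[0,1]$, and there
$$f_z(s)=(\lambda r)^{-2}u_z(x+\lambda rs\nu,t).$$
By (T1), Lemma 4 applies. The points $y_i=(x+i\lambda^2r\nu,t)$, $0\le i\le K$, lie in $\mathcal D_j$. They lie in $G$ because $f_{z_0}$ is increasing. The induction hypothesis gives
$$|V(y)|\le C\lambda\max_i[u_z(y_i)]_{d_j}+C\lambda^{K+1}\le C\lambda^{j+1}.$$

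*(iii) $|x|=R'\sqrt{-t}$.* Here $|V|\le C\le C\Phi$, where
$$\Phi(x,t)=|t|^{-n/2}\exp\Big(\frac{|x|^2}{4|t|}-\frac{R'^2}4\Big).$$
The function $\Phi$ is positive and caloric for $t<0$.

The maximum principle now gives $|V|\le C\lambda^{j+1}+C\Phi$ in $G\cap\mathcal D'$. In $\mathcal D_{j+1}$ we have $|x|\le\frac12R'\sqrt{-t}$, so
$$\Phi\le\lambda^{-nN}e^{-3R'^2/16}\le\lambda^{j+1}$$
for small $\lambda$, because $R'$ is a fixed multiple of $\log(1/\lambda)$. This completes the induction. ∎

**Lemma 6 (semialgebraic Sard lemma).** *Let $P$ be a polynomial of degree at most $d$ on $\mathbb R^{n+1}$, let $B$ be a unit ball, and let $a,b>0$. The time projection of*
$$X=\{z\in B:|P|\le a,\ |\nabla P|\le a,\ \partial_tP\ge b\}$$
*is covered by $C(n,d)$ intervals of length at most $(2n+2)a/b$.*

*Proof.* The sets $X$ form a semialgebraic family, with parameters $P,B,a,b$. By semialgebraic choice there is a section $t\mapsto(x(t),t)\in X$ over $\pi_t(X)$ that is semialgebraic jointly in $t$ and the parameters.

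By $C^1$ cell decomposition, $\pi_t(X)$ is a union of at most $C(n,d)$ points and open intervals, such that on each interval every coordinate $x_i(t)$ is $C^1$ and monotone. For both facts see [vdD, Chapters 3, 6 and 7].

On such an interval $I$ we have $\frac d{dt}P(x(t),t)\ge b-a|x'(t)|$ and $\int_I|x'|\le2n$. Integrating gives $b|I|\le2a+2na$. ∎

*Proof of Proposition 3.* Fix $N$, take $K=16N$, and let $F$ be as in (T3). By (K2) and (T1), the points $y_\pm=(\pm r_0e,-r_0^2)$ satisfy $u_z(y_\pm)\ge cr_0^2$ for all $z\in A$. In particular they lie in $G\cap\mathcal D_K$ for small $\lambda$. Lemma 5 gives a polynomial $P$ of degree at most $d_K$ with
$$|F-P|\le Cr_0^{16}\qquad\text{on }A.$$

Let $z\in E_0$. The ball of radius $r_0^{12}$ about $z$ lies in $A$, and $|D^2F|\le Cr_0^{-8}$ there by (2.2). So on this ball $P$ differs from the first-order Taylor polynomial of $F$ at $z$ by at most $Cr_0^{16}$. Scaling, and the equivalence of norms on polynomials of degree at most $d_K$, give
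$$|DP(z)-DF(z)|\le Cr_0^4.$$

Since $b\ge a\ge r_0^3$, for small $\lambda$ we obtain
$$E_0\subset\{|P|\le2a,\ |\nabla P|\le2a,\ \partial_tP\ge b/2\}.$$
By Lemma 6, $\pi_t(E_0)$ is covered by $C$ intervals of length $r_0^{1/2}=\lambda^{N/2}$, with $C$ independent of $\lambda$ and $z_0$.

The set $E$ is covered by $C\lambda^{-50(n+1)}$ sets of the form $E_0$. As this holds for all small $\lambda$, the upper Minkowski dimension of $\pi_t(E)$ is at most $100(n+1)/N$. Let $N\to\infty$. ∎

## 4. The lower strata are locally tame

Fix $z_*\in\Sigma\setminus\Sigma_{n-1}$. Choose coordinates in which $M_{z_*}$ is diagonal with its first two entries positive, and put $e=e_1$. Let $E$ be the intersection of $\Sigma$ with a small closed ball about $z_*$. For $z\in E$ define the $(n-2)$-dimensional space
$$\Pi_z=\{M_ze_1,M_ze_2\}^\perp.$$
Since $0\le M_z\le I$, we have $p_z(x)\ge\frac12|M_zx|^2$. By continuity of $M_z$, if the ball is small there is $c_*>0$ with
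$$p_z(x)\ge c_*\operatorname{dist}(x,\Pi_z)^2,\qquad\operatorname{dist}(e,\Pi_z)\ge\tfrac12\qquad(z\in E).\tag{4.1}$$
Given $\eta\in(0,1)$, put $\mu=c_*\eta^2/2$ and choose a small $\bar r$ with $\omega(\bar r)\le\mu/4$. Then (K2) gives
$$u_z>\mu r^2\quad\text{in }Q_r\cap\{\operatorname{dist}(x,\Pi_z)\ge\eta r\}\qquad(z\in E,\ r\le\bar r).\tag{4.2}$$

### 4.1. Two linear estimates

**Lemma 7.** *For every $\varepsilon>0$ there is $c>0$ such that $\partial_tu_z(re,-r^2)\ge cr^\varepsilon$ for all $z\in E$ and $0<r\le c$.*

*Proof.* Put $\theta(x,t)=(\partial_tu_z)(rx,r^2t)$ and $\varrho(x)=\operatorname{dist}(x,\Pi_z)$. Let $\eta<\frac1{10}$, to be chosen. By (4.2), for $r\le r(\eta)$ the function $\theta$ is positive and caloric in $Q_3\cap\{\varrho>\eta/2\}$. Harnack's inequality gives
$$\theta(\cdot,-\tfrac12)\ge c_1\theta(e,-1)\quad\text{in }B_{1/4}(e),\qquad c_1=c_1(n).$$

Let $\phi$ be caloric in $B_2\times(-\frac12,0]$ with zero lateral values. As its initial value take a fixed nonzero bump function supported in $B_{1/4}(e)$, with values in $[0,1]$. Then $\phi\le1$, and $\phi\ge2c_2$ in $Q_{1/2}$ for some $c_2=c_2(n)>0$.

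The function $\psi=\log(2/\varrho)/\log(2/\eta)$ is harmonic off $\Pi_z$, nonnegative in $B_2$, and equal to $1$ on $\{\varrho=\eta\}$. By comparison,
$$\theta\ge c_1\theta(e,-1)(\phi-\psi)\qquad\text{in }(B_2\cap\{\varrho>\eta\})\times(-\tfrac12,0].$$

Choose $L>2$ with $L^{-\varepsilon}\le c_1c_2$. Then choose $\eta<1/(2L)$ so small that $\log(4L)/\log(2/\eta)\le c_2$. We get
$$\theta(e/L,-L^{-2})\ge L^{-\varepsilon}\theta(e,-1).$$
Iterate this inequality, starting from $r\in[r(\eta)/L,r(\eta)]$. In that range $\partial_tu_z(re,-r^2)$ has a positive lower bound, by compactness and (1.1). ∎

Let $\mathcal W(\eta)$ be the class of bounded continuous functions $w$ on $Q_1$ such that $|w|$ is subcaloric and $w$ is caloric in $\{\operatorname{dist}(x,\Pi)>\eta\}$, for some $(n-2)$-dimensional linear subspace $\Pi$.

**Lemma 8.** *There is $C_0=C_0(n)$ such that for every $L\ge8$ there is $\eta\in(0,\frac14)$ with the following property. For all $w\in\mathcal W(\eta)$ and $y\in\overline{Q_\eta}$,*
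$$\|w\|_{1/L}\le C_0L^{-2}\|w\|_1+C_0L\|w\|_{1/L^2},\tag{4.3}$$
$$\|w\|_{1/4}\le C_0\Big\|\int_0^1w(\cdot+\tau y)\,d\tau\Big\|_{1/2}+\frac1{32}\|w\|_1.\tag{4.4}$$

*Proof.* Consider sequences $\eta_j\to0$, $y_j\in\overline{Q_{\eta_j}}$ and $w_j\in\mathcal W(\eta_j)$ with $\|w_j\|_1=1$. After rotations, $\Pi$ does not depend on $j$.

A subsequence of $w_j$ converges locally uniformly off $\Pi\times\mathbb R$ to a caloric function $h$ with $|h|\le1$. The averages $\bar w_j=\int_0^1w_j(\cdot+\tau y_j)\,d\tau$ converge to $h$ in the same sense. The set $\Pi\times\mathbb R$ is removable for bounded caloric functions, by comparison with small multiples of $\log\operatorname{dist}(x,\Pi)$. So $h$ is caloric in $Q_1$, and
$$\|h\|_r\le\liminf\|w_j\|_r,\qquad\|h\|_{1/2}\le\liminf\|\bar w_j\|_{1/2}.$$
The $L^1$–$L^\infty$ estimate for the subcaloric functions $|w_j|$ and dominated convergence give
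$$\limsup\|w_j\|_r\le C(n)\|h\|_{2r}\qquad(r\le\tfrac14).$$

Finally, $l(x)=h(0)+\nabla h(0)\cdot x$ satisfies $\|h-l\|_r\le C(n)r^2$ for $r\le\frac12$, and $\|l\|_{2/L}\le2L\|l\|_{1/L^2}$. Therefore
$$\|h\|_{2/L}\le2L\|h\|_{1/L^2}+C(n)L^{-2}.$$
If $C_0$ is large in terms of $n$, these inequalities show that neither (4.3) nor (4.4) can fail along the whole sequence. This proves the lemma. ∎

### 4.2. Comparing translates

Fix $\varepsilon\in(0,\frac1{10}]$. Choose $L\ge8$ with $C_0L^{-\varepsilon}\le\frac14$, then $\eta$ from Lemma 8, and then $\mu,\bar r$ as in (4.2). For $z_0\in E$ and small $y\in\mathbb R^{n+1}$, define
$$w_y=u_{z_0+y}-u_{z_0},\qquad\rho(y)=\inf\{\rho\in(0,\bar r]:\|w_y\|_s\le\mu s^2\text{ for all }s\in[\rho,\bar r]\}.$$
Since $|w_y|\le C|y|$, we have $\rho(y)\le C|y|^{1/2}$. By continuity,
$$\|w_y\|_{\rho(y)}=\mu\rho(y)^2\qquad\text{if }\rho(y)>0.\tag{4.5}$$

**Lemma 9.** *For small $y$ and $\rho(y)\le s\le\bar r$,*
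$$\|w_y\|_s\le C\big(|y|s^{2-\varepsilon}+\rho(y)^{1-\varepsilon}s^{1+\varepsilon}\big).\tag{4.6}$$
*If $y$ is small and $z_0+y\in E$, then $\rho(y)=0$.*

*Proof.* For $s\in[\rho(y),\bar r]$, both $u_{z_0}$ and $u_{z_0+y}$ are positive in $Q_s\cap\{\operatorname{dist}(x,\Pi_{z_0})\ge\eta s\}$, by (4.2). Hence $w_y(s\,\cdot,s^2\,\cdot)\in\mathcal W(\eta)$.

Let $s_i=\bar rL^{-i}$ and $m_i=\|w_y\|_{s_i}$, and let $I$ be an index with $s_I\ge\rho(y)$. By (4.3),
$$m_i\le C_0L^{-2}m_{i-1}+C_0Lm_{i+1}\qquad(0<i<I).$$
The positive numbers
$$b_i=m_0(s_i/s_0)^{2-\varepsilon}+\mu s_I^{1-\varepsilon}s_i^{1+\varepsilon}$$
satisfy $b_0\ge m_0$ and $b_I\ge m_I$. By the choice of $L$, they also satisfy
$$C_0L^{-2}b_{i-1}+C_0Lb_{i+1}\le\tfrac12b_i.$$
So a positive maximum of $m_i/b_i$ cannot occur at an interior index. Therefore $m_i\le b_i$ for $0\le i\le I$.

If $\rho(y)>0$, take $I$ maximal, so that $s_I<L\rho(y)$. If $\rho(y)=0$, let $I\to\infty$. Since $m_0\le C|y|$ and $\|w_y\|_s$ is monotone in $s$, (4.6) follows.

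If $z_0+y\in E$ and $y$ is small, then (K2) gives, for all $s\le\bar r$,
$$\|w_y\|_s\le\big(2\omega(\bar r)+\|p_{z_0+y}-p_{z_0}\|_1\big)s^2\le\mu s^2.$$
Thus $\rho(y)=0$. ∎

The next lemma shows that a translate into the past, by a time $r^2$, separates from $u_{z_0}$ at a scale not much smaller than $r$.

**Lemma 10.** *If $r$ is small and $y=(x,-r^2)$ with $|x|\le r^{1-\varepsilon}$, then $\rho(y)\ge r^{1+4\varepsilon}$.*

*Proof.* Put $\delta=r^{1-\varepsilon}$ and $\rho=\rho(y)$. We may assume $\rho\le\delta$. Let
$$J=y\cdot Du_{z_0}$$
be the derivative of $u_{z_0}$ in the fixed direction $y$. It is continuous, caloric in $\{u_{z_0}>0\}$, and zero elsewhere. Hence $|J|$ is subcaloric, and $J(s\,\cdot,s^2\,\cdot)\in\mathcal W(\eta)$ for all $s\le\bar r$. Also
$$w_y=\int_0^1J(\cdot+\tau y)\,d\tau.$$

Set $\Lambda(s)=\delta s^{2-\varepsilon}+\rho^{1-\varepsilon}s^{1+\varepsilon}$. By (4.4) and (4.6),
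$$\|J\|_{s/4}\le C\Lambda(s)+\tfrac1{32}\|J\|_s\qquad(\delta/\eta\le s\le\bar r).$$
Since $\Lambda(s)\le16\Lambda(s/4)$, the ratio $X(s)=\|J\|_s/\Lambda(s)$ satisfies $X(s/4)\le C+\frac12X(s)$ in this range. Moreover $X(\bar r)\le C$. Iterating down to a scale between $\delta$ and $\delta/\eta$ gives
$$\|J\|_\delta\le C\Lambda(\delta)\le C\big(r^{3-4\varepsilon}+\rho^{1-\varepsilon}r^{1-\varepsilon^2}\big).$$

On the other hand, Lemma 7 and (2.1), applied at the point $(r^2e,-r^4)\in Q_\delta$, give
$$\|J\|_\delta\ge cr^{2+2\varepsilon}-Cr^{3-\varepsilon}.$$
As $3-4\varepsilon>2+2\varepsilon$, we conclude that $\rho^{1-\varepsilon}\ge cr^{1+2\varepsilon+\varepsilon^2}$. The lemma follows because $(1+4\varepsilon)(1-\varepsilon)>1+2\varepsilon+\varepsilon^2$. ∎

### 4.3. Verification of tameness

**Proposition 11.** *The set $E$ is tame.*

*Proof.* Given $N$, use Section 4.2 with $\varepsilon=1/(8N)$.

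**(T1).** For $z\in E_0$ and $r\in[r_0,r_1]$, Lemma 9 gives
$$\|u_z-u_{z_0}\|_{2Rr}\le C\lambda^{50}(2Rr)^{2-\varepsilon}\le CR^2\lambda^{49}r^2.$$
Passing from $E_0$ to $A$ adds at most $Cr_0^4$. This proves (T1) for small $\lambda$.

**(T3).** By (4.1), $p_{z_0}(e)\ge c_*/4$. By (2.1), Lemma 7 and $\partial_tu\ge0$, we may take $a=Cr_0$ and $b=cr_0^{1/4}$.

**(T2).** It suffices to show that, for small $\lambda$ and $y$ as in (T2), the function $u_{z_0+y,\lambda r}$ is within $\varepsilon_0/2$ of some $\frac12(x\cdot\nu)_+^2$ in $\widetilde Q_2$. Indeed, by (T1), the functions $U_z=u_{z+y,\lambda r}$ then differ from it by at most $\lambda^4$. So they are $\nu$-flat, and $U_z(0)\ge\lambda^4$.

Suppose the claim fails along a sequence $\lambda_j\to0$, with corresponding points $z_0$ and $y=(x,-r^2)$. We omit the index on these quantities. Since $r\le\lambda^7$, we have $|x|\le Rr\le r^{1-\varepsilon}$. Lemma 10 and $r\ge\lambda^N$ give
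$$\rho:=\rho(y)\ge r^{1+4\varepsilon}\ge\lambda^{1/2}r.$$
Thus $\kappa:=\lambda r/\rho\to0$ and $|y|\rho^{-\varepsilon}\to0$. Also $\rho\le C|y|^{1/2}\to0$.

Put $W_j=u_{z_0+y,\rho}$. Then
$$0<W_j(0)=2\lambda^4\kappa^2\to0.$$
The spatial Hessians of the nonnegative functions $W_j$ are uniformly bounded. Moreover $\partial_tW_j\to0$ locally uniformly, since $\partial_tu$ is continuous and vanishes on $E$. A subsequence therefore converges locally uniformly in $\mathbb R^{n+1}$ to a time-independent solution $W$ with quadratic growth. By nondegeneracy, $0\in\partial\{W>0\}$.

We may assume that $p_{z_0}\to p$. By (K2), (4.5) and (4.6),
$$\sup_{B_1}|W-p|=\mu,\qquad\sup_{B_S}|W-p|\le CS^{1+\varepsilon}\quad(S\ge1).$$
So $W-p$ is nonzero and has subquadratic growth. Hence $W$ is not a homogeneous quadratic polynomial. By (K4), there is a fixed $s>0$ such that $s^{-2}W_j(s\,\cdot,s^2\,\cdot)$ is flat for all large $j$.

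By (K3), in a fixed neighbourhood of the origin the free boundaries of the $W_j$ are uniformly smooth, and the $W_j$ are uniformly smooth up to them. By (2.3), there is a free boundary point $(\xi_j,0)$ with
$$|\xi_j|\le2W_j(0)^{1/2}=o(\kappa).$$
At this point $W_j=0$ and $DW_j=0$. From the positive side, $\nabla^2W_j=\nu_j\otimes\nu_j$ there, where $\nu_j$ is the inner spatial unit normal. Since $\kappa\to0$, Taylor's formula gives
$$\sup_{(\xi,\tau)\in\widetilde Q_2}\Big|\kappa^{-2}W_j(\kappa\xi,\kappa^2\tau)-\tfrac12(\xi\cdot\nu_j)_+^2\Big|\to0.$$
But $\kappa^{-2}W_j(\kappa\,\cdot,\kappa^2\,\cdot)=u_{z_0+y,\lambda r}$, a contradiction. ∎

## 5. The top stratum is tame

Let $E\subset\Sigma_{n-1}$ be compact. We use the notation of (K5) and put $\gamma=\beta/20$. We first separate the two sides of the contact set.

**Lemma 12.** *There is $r_*>0$ such that, for every $z\in E$, the function*
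$$u_z^+=u_z\,\chi_{\{x_n+q_2(x',t)>0\}}$$
*is a solution in $\mathcal O=\{-r_*^2<t<0,\ |x|<|t|^{(1-\gamma)/2}\}$. Moreover, for $r\le r_*$,*
$$\|u_z^+-\tfrac12(x\cdot e_z)_+^2\|_r\le Cr^3.\tag{5.1}$$

*Proof.* Write $\zeta=x_n+q_2(x',t)$. We show that $u_z=0$ on $\{\zeta=0\}\cap\mathcal O$.

Fix $\bar t=-r^2$ and $|\bar x'|\le r^{1-\gamma}$, with $r$ small. Put $h=r^{1+\beta/3}$ and $\kappa=r^{1+\beta/4}$, and let
$$\mathcal U=\{|x'-\bar x'|<r,\ \ \bar t-r^2<t\le\bar t,\ \ |\zeta|<h\}.$$
In $\mathcal U$ we have
$$|q_2|+|\nabla q_2|^2\le Cr^{2-2\gamma}\le h,\qquad|x_n|\le2h,\qquad q_1\le-cr^2.$$
Also $\mathcal U\subset Q_{Cr^{1-\gamma}}$ and $(1-\gamma)(3+\beta)\ge3+\frac45\beta$. Hence (K5) yields
$$u_z\le\tfrac12\zeta^2-cr^2|\zeta|+Cr^{3+4\beta/5}\qquad\text{in }\overline{\mathcal U}.$$

Consider the nonnegative barrier
$$\Theta=\tfrac12(1-4n\kappa)\zeta^2+\kappa\big(|x'-\bar x'|^2+\bar t-t\big).$$
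We have $H(\frac12\zeta^2)=1+|\nabla q_2|^2+\zeta Hq_2=1+O(h)$ and $h=o(\kappa)$. Therefore
$$H\Theta=(1-4n\kappa)(1+O(h))+(2n-1)\kappa\le1.$$

The quantity $2n\kappa h^2+Cr^{3+4\beta/5}$ is $o(r^2h)$, so $u_z\le\Theta$ where $|\zeta|=h$. It is also $o(\kappa r^2)$, so $u_z\le\Theta$ on the rest of the parabolic boundary of $\mathcal U$. On $\{u_z>\Theta\}$ we have $u_z>0$, hence $H(u_z-\Theta)\ge0$. The maximum principle gives $u_z\le\Theta$ in $\mathcal U$. In particular, $u_z$ vanishes at the point with $x'=\bar x'$, $t=\bar t$ and $\zeta=0$.

Thus $u_z$ and $Du_z$ vanish on the smooth hypersurface $\{\zeta=0\}\cap\mathcal O$, and so $u_z^+$ is a solution in $\mathcal O$. Estimate (5.1) follows from (K5), because $|x_n|\le Cr^2$ at points of $Q_r$ where $\zeta$ and $x_n$ have different signs. ∎

**Proposition 13.** *The set $E$ is tame.*

*Proof.* By (K5), $\|u_z-p_z\|_s\le Cs^3$ for $z\in E$. Combining this with $|u_z-u_{z_0}|\le C|z-z_0|$ at the scale $s=|z-z_0|^{1/3}$ gives
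$$\|p_z-p_{z_0}\|_1\le C|z-z_0|^{1/3}.$$
Either sign of $e_z$ is allowed in (K5) and Lemma 12. Given a choice of $e_{z_0}$, we choose the other signs so that
$$|e_z-e_{z_0}|\le C\lambda^{16}\qquad(z\in E_0).\tag{5.2}$$

**(T1).** For $z\in A$ and $r\in[r_0,r_1]$,
$$\|u_z-u_{z_0}\|_{2Rr}\le C\lambda^{16}R^2r^2+CR^3r^3+Cr_0^4\le CR^3\lambda^7r^2\le\lambda^6r^2.$$

**(T2).** Let $y=(x,-r^2)$ be as in (T2). Then
$$\tfrac12(x\cdot e_{z_0})^2=2\lambda^6r^2+O(R^3\lambda^7r^2).$$
Choose the sign of $\nu=e_{z_0}$ so that $x\cdot\nu=(2+o(1))\lambda^3r$.

Given $z\in A$, take $z'\in E_0$ with $|z-z'|\le r_0^4$, and put $(\hat x,\hat t)=y+z-z'$. By (5.2),
$$\hat x\cdot e_{z'}=(2+o(1))\lambda^3r.$$
The polynomial $q_2$ associated with $z'$ is $O(R^2r^2)=o(\lambda^3r)$ at this point. Hence $u_{z'}^+(\hat x,\hat t)=u_z(y)$, which is positive by (T1). Define
$$U_z(\xi,\tau)=(\lambda r)^{-2}u_{z'}^+(\hat x+\lambda r\xi,\ \hat t+\lambda^2r^2\tau).$$
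For $(\xi,\tau)\in\widetilde Q_2$ the argument lies in $\mathcal O\cap Q_{2Rr}$, because $r\le\lambda^7$ and $R=\log(1/\lambda)$. So $U_z$ is a solution with $U_z(0)>0$, and it equals $u_{z+y,\lambda r}$ where it is positive. By (5.1) and (5.2),
$$|U_z-\tfrac12(\xi\cdot\nu)_+^2|\le CR^3r\lambda^{-2}+C\lambda^2\le\varepsilon_0\qquad\text{in }\widetilde Q_2.$$

**(T3).** Take $e=e_{z_0}$ and let $z\in E_0$. In backward cylinders of radius $r_0/4$ about $(\pm r_0e,-r_0^2)$, the function $u_z-p_z-q_z$ is caloric and $O(r_0^{3+\beta})$. The contributions of $\nabla p_z$ to $\nabla F$ cancel by oddness, and so do those of $\partial_t(x_nq_2)$ to $\partial_tF$. Interior estimates and (2.1) give
$$|F(z)|+|\nabla F(z)|\le Cr_0^2,\qquad\partial_tF(z)=2r_0|e\cdot e_z|\,\partial_tq_1+O(r_0^{1+\beta})\ge cr_0.$$
Thus we may take $a=Cr_0^2$ and $b=cr_0$. ∎

## 6. Proof of Theorem 1

A compact subset of $\Sigma_{n-1}$ is tame by Proposition 13. A compact subset of $\Sigma\setminus\Sigma_{n-1}$ is covered by finitely many tame sets by Proposition 11. In both cases, Proposition 3 shows that its time projection has upper Minkowski dimension zero.

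The set $\Sigma$ is relatively closed in $\Omega\times(0,T)$, and so is $\Sigma_{n-1}$ by the continuity of $p_z$. Hence $\Sigma_{n-1}$ and $\Sigma\setminus\Sigma_{n-1}$ are both countable unions of compact sets. Therefore $\mathcal S$ is a countable union of sets of upper Minkowski dimension zero, so it has packing dimension zero and Hausdorff dimension zero.

For $t\notin\mathcal S$, every free boundary point at time $t$ is regular. By (K3), the free boundary at that time is a $C^\infty$ hypersurface. ∎
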